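\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{othm}{Theorem}
\renewcommand{\theothm}{\Alph{othm}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\Reg}{\mathcal R}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fourier frames on curves and surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be arc length on a curve, or surface measure on a hypersurface, in $\RR^d$. We determine when $L^2(\mu)$ has a frame of exponentials $e^{2\pi i\lambda\cdot x}$. We treat piecewise analytic curves without cusps or tangential contacts, compact hypersurfaces of non-vanishing curvature, and all compact analytic surfaces in $\RR^3$. The answer is the same in the three cases: a frame exists if and only if the Gauss image contains no projective line. In particular a simple closed analytic curve has a Fourier frame exactly when it is not planar. We also show that every closed Riemannian manifold has an isometric embedding which carries a Fourier frame, although no closed hypersurface carries one.
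\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Spectra and Fourier frames}

Given a finite measure $\mu$ of compact support in $\RR^d$, one would like to expand the functions of $L^2(\mu)$ in series of the exponentials $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$. In the best case there is a set $\Lambda$ for which $E_\Lambda=\{e_\lambda:\lambda\in\Lambda\}$ is an orthogonal basis, and $\mu$ is then called \emph{spectral}. For Lebesgue measure on a set, Fuglede \cite{Fu} conjectured that this happens exactly when the set tiles space by translations. This is true for convex bodies \cite{LM} and false in general \cite{Tao}, according to \cite{Zh} already in the plane.

A stable expansion needs much less than orthogonality. Write $\ft{f\mu}(\lambda)=\int f\,\overline{e_\lambda}\,d\mu$. The system $E_\Lambda$ is a \emph{Fourier frame} for $\mu$ if there are $A,B>0$ such that
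\begin{equation}\label{frame}
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\ft{f\mu}(\lambda)|^2\le B\|f\|^2\qquad(f\in L^2(\mu)).
\end{equation}
Every $f$ then has an expansion $\sum c_\lambda e_\lambda$ with $\sum|c_\lambda|^2$ comparable to $\|f\|^2$. Orthogonal bases and Riesz bases of exponentials are frames. Lebesgue measure on a bounded set always has a Fourier frame, but a singular measure need not have one. The purpose of this paper is to decide which curves and surfaces do.

\subsection{Measures on curves and surfaces. Previous work.}

Curves and surfaces will always be equipped with their length or area measure. The simplest example that is not contained in a line is a pair of perpendicular segments. Its spectrality was studied by Lai, Liu and Prince \cite{LLP}, by Ai, Lu and Zhou \cite{ALZ} and by Kolountzakis and Wu \cite{KW}. The case left open in \cite{KW}, the plus space, was settled by Lu \cite{Lu} and by Kolountzakis and Lai \cite{KL}. General pairs of segments are treated in \cite{KSW,Wu}.

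Many of these measures are not spectral, but they all have frames. Once curvature is present even frames may fail to exist. We collect the results closest to ours.

\begin{othm}\label{th:known}
{\rm(\cite{Lev,LLP,ILLW,KL,CL})}
\begin{enumerate}
\item Two perpendicular segments have a Fourier frame, and so does the boundary of a convex polytope.
\item A small spherical cap has a Fourier frame.
\item The boundary of a smooth convex body of positive curvature has no Fourier frame.
\item A smooth closed plane curve of positive curvature with finitely many self-intersections, all transversal, has no Fourier frame with $A=B$.
\item A hemisphere has no Fourier frame, and neither has a closed immersed hypersurface of non-vanishing Gaussian curvature.
\end{enumerate}
\end{othm}

The positive results come from combining flat pieces, or from projecting the measure onto a subspace and using a Fourier basis there. The projection principle for orthogonal bases is Theorem 1.2 of \cite{KW}. The negative results concern sets which have a normal in every direction. One might therefore guess that a curved set needs a good projection in order to have a frame, and that closed manifolds never have one. We will see that both guesses are wrong.

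\subsection{Main results}

Let $d\ge2$ and let $\PP^{d-1}$ be the space of lines through the origin of $\RR^d$, which we call \emph{directions}. A \emph{projective line} is the set of all directions in a two-dimensional subspace. The \emph{Gauss image} of a curve is the set of its tangent directions, and that of a hypersurface is the set of its normal directions.

\begin{definition}\label{d:curve}
A \emph{piecewise analytic curve} is the image of a $C^1$ map $\gamma:X\to\RR^d$ of unit speed, where $X$ is a finite disjoint union of compact intervals and circles, such that
\begin{enumerate}
\item $X$ can be cut into finitely many closed intervals, the \emph{pieces}, on each of which $\gamma$ is real analytic up to the endpoints;
\item $\gamma'(s)$ and $\gamma'(t)$ are linearly independent whenever $s\ne t$ and $\gamma(s)=\gamma(t)$.
\end{enumerate}
\end{definition}

Thus corners, crossings, junctions of several arcs and disconnected curves are allowed, while cusps and tangential contacts are not. Every finite union of segments is an example.

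\begin{theorem}\label{th:curves}
A piecewise analytic curve in $\RR^d$ has a Fourier frame if and only if its Gauss image contains no projective line.
\end{theorem}

In the plane the condition says that some direction is not tangent to the curve. In space it is much weaker. An analytic arc with infinitely many tangents parallel to a plane is itself parallel to that plane, so we obtain the following.

\begin{corollary}\label{c:closed}
A simple closed regular analytic curve in $\RR^d$ has a Fourier frame if and only if it does not lie in a plane.
\end{corollary}

For instance $(\cos t,\sin t,\eps\cos2t)$ has a Fourier frame for every $\eps\ne0$, and none for $\eps=0$. We prove the existence part of Theorem \ref{th:curves} in Section \ref{s:curves}.

The same criterion governs hypersurfaces. These are understood to be smooth, compact and embedded, with a smooth boundary which may be empty. They need not be connected.

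\begin{theorem}\label{th:surfaces}
Let $S\subseteq\RR^d$ be a hypersurface. If its Gauss image contains no projective line then $S$ has a Fourier frame. The converse holds in each of the following cases:
\begin{enumerate}
\item the Gaussian curvature of $S$ vanishes nowhere;
\item $d=3$, and $S$ and its boundary are real analytic.
\end{enumerate}
\end{theorem}

So a smoothly bounded closed region $S$ of the sphere has a Fourier frame if and only if $S\cup(-S)$ contains no great circle. Theorems \ref{th:curves} and \ref{th:surfaces} together settle the problem for all compact analytic curves and surfaces in $\RR^3$.

No closed hypersurface has a Fourier frame, whatever its curvature (Remark \ref{r:closed}). Our last result shows that this is due to the codimension, and not to the topology or the metric.

\begin{theorem}\label{th:manifolds}
Let $M$ be a closed smooth submanifold of the unit sphere of $\RR^n$, of positive dimension. Its image under
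$$
x\mapsto(x,\ x\otimes x,\ x\otimes x\otimes x)
$$
has a Fourier frame. Consequently every closed Riemannian manifold has an isometric embedding in a Euclidean space whose image has a Fourier frame.
\end{theorem}

Theorem \ref{th:manifolds} and the existence part of Theorem \ref{th:surfaces} are proved in Section \ref{s:surfaces}. The non-existence parts of Theorems \ref{th:curves} and \ref{th:surfaces} are proved in Section \ref{s:lines}. They refine the stationary phase argument of Iosevich, Lai, Liu and Wyman \cite{ILLW}, which was also the starting point of Chen and Liu \cite{CL}.

All our frames come from one criterion, given in Section \ref{s:screens}. The difficulty on a closed manifold is that every phase $\lambda\cdot x$ has critical points. Near these points $e_\lambda$ oscillates slowly, and if this happens too often the upper bound in \eqref{frame} fails. We produce local frequencies of size $R$ from vectors $\lambda$ of much larger size $RK$, which are almost normal, to second order, at the place where they are needed. The real critical points of these vectors are then so narrow that their total effect is summable. For flat pieces, the use of long, almost normal frequencies goes back to \cite{Lev,ILLW}.

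We do not settle the case of tangential contacts, the converse in Theorem \ref{th:surfaces} for other degenerate hypersurfaces, or the classification in intermediate codimension. Our frames are not explicit, since their construction ends with a discretization theorem.

\section{Frame measures and screens}\label{s:screens}

The letters $c,C$ denote positive constants which may change from line to line, and $\|\cdot\|$ is the $L^2$ norm. As in \cite{DHW}, a positive measure $\nu$ on $\RR^d$ is a \emph{frame measure} for $\mu$ if \eqref{frame} holds with $\int|\ft{f\mu}|^2d\nu$ in place of the sum. We use the following theorem of Freeman and Speegle, which extends the method of \cite{NOU}.

\begin{othm}\label{th:FS}
{\rm(\cite[Theorem 1.3]{FS})} Let $\nu$ be a $\sigma$-finite Borel measure on $\RR^d$ and let $\Phi$ be a bounded measurable map from $\RR^d$ to a separable Hilbert space. If $\int|\langle f,\Phi(\lambda)\rangle|^2d\nu(\lambda)$ is comparable to $\|f\|^2$ for all $f$, then there is a sequence $(\lambda_i)$ such that $(\Phi(\lambda_i))$ is a frame.
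\end{othm}

It follows that we may work with measures, and that we may ignore compact errors.

\begin{lemma}\label{l:compact}
Suppose that for some positive measure $\nu$ and some compact operator $T$ on $L^2(\mu)$, with values in a Hilbert space, we have
$$
c\|f\|^2-\|Tf\|^2\le\int|\ft{f\mu}|^2d\nu\le C\|f\|^2\qquad(f\in L^2(\mu)).
$$
Then $\mu$ has a Fourier frame.
\end{lemma}

\begin{proof}
Add to $\nu$ the Lebesgue measure on the unit ball. If the result is not a frame measure, there are unit vectors $f_i$, converging weakly to some $f$, for which the integrals tend to $0$. By Fatou's lemma the entire function $\ft{f\mu}$ vanishes on the ball, so $f=0$. Then $Tf_i\to0$, which contradicts the hypothesis.

So we have a frame measure. It is locally finite, as we see by taking $f=e_\lambda$, and Theorem \ref{th:FS} applies to $\Phi(\lambda)=e_\lambda$. The upper frame bound limits the number of times a frequency is repeated, so the repetitions can be deleted.
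\end{proof}

For the rest of this section $X$ is a compact Riemannian manifold of dimension $k$, possibly with boundary, and $\gamma:X\to\RR^d$ is an immersion with Lipschitz derivative. We assume that $\gamma$ is either injective or as in Definition \ref{d:curve}. A \emph{crossing} is a fibre of $\gamma$ with more than one point. By transversality and compactness there are finitely many crossings, each of them finite. We let $\mu$ be the image of the volume measure, identify $L^2(\mu)$ with $L^2(X)$, and write $\FF f=\ft{f\mu}$. Multiplying $\mu$ by a density bounded above and below does not affect the existence of frames.

For $u\in\RR^d$ let $u_x\in T_x^*X$ be the differential of $u\cdot\gamma$ at $x$. This is the local frequency of $e_u$ at $x$. For $j\ge1$ put
$$
R_j=2^j,\qquad K_j=2^{j/(k+5)},\qquad\rho_j=K_j/R_j.
$$
We often omit the index $j$. Put also
$$
q(\zeta)=(1+|\zeta|^2)^{-1/8}-(1+|\zeta|^2)^{-1},
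$$
so that $q(\zeta)^2$ is comparable to $\min(|\zeta|^4,|\zeta|^{-1/2})$.

\begin{definition}\label{d:screen}
A \emph{screen} is a sequence of positive measures $\tau_j$ on $\RR^d$, of mass at most $CK_j$ and supported in $\{|u|\le CK_j\}$, with the following property. For each $x\in X$ the image of $\tau_j$ under $u\mapsto u_x$ has a density $a_j(x,\cdot)$ on $T_x^*X$, and
\begin{equation}\label{upper}
a_j(x,\zeta)\le Cq(\zeta)^2+b_j(x),\qquad\sum_jb_j(x)\le C,
\end{equation}
for some Borel functions $b_j\ge0$. The screen \emph{covers} a set $Y\subseteq X$ if $a_j(x,\zeta)\ge c$ for all $j$, all $x\in Y$ and $\frac14\le|\zeta|\le4$.
\end{definition}

\begin{theorem}\label{th:screens}
Suppose that $X$ is a finite union of sets, each covered by a screen. Suppose also that for each crossing, and each point $x$ in it, there is a screen which covers $\{x\}$ and satisfies $a_j(x',\cdot)\le C/K_j$ at the other points $x'$ of the crossing. Then $\mu$ has a Fourier frame.
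\end{theorem}

We need some notation. Cover $X$ by finitely many charts, each identified with a convex subset of $\RR^k$, on which $\gamma$ is bi-Lipschitz and lengths are distorted by a factor of at most $2$. A function supported in a chart is regarded as a function on $\RR^k$, by multiplying it by the volume density and extending it by zero. This changes norms by bounded factors and gives $\FF f(\lambda)=\int f(s)e^{-2\pi i\lambda\cdot\gamma(s)}ds$. The densities $a_j$ are then also read in the chart. We write $p_j(D)$ for the Fourier multiplier $p(\xi/R_j)$ on $\RR^k$.

Fix a real, even, smooth function $\Psi$ supported in the unit ball of $\RR^d$, with $\|\Psi\|=1$. Put
$$
\Psi_j(y)=\rho^{-d/2}\Psi(y/\rho),\qquad\psi_y(x)=\Psi_j(\gamma(x)-y),
$$
so that $\int\psi_y(x)^2dy=1$ for all $x$. Given a screen, let $\sigma_j$ be $R^k$ times the image of $\tau_j$ under $u\mapsto Ru$, and let
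$$
\nu_j=\sigma_j*|\ft{\Psi_j}|^2 .
$$
The next Lemma says that $\nu_j$ examines $f$ on small patches, and that these patches are practically flat.

\begin{lemma}\label{l:local}
\begin{enumerate}[\rm(i)]
\item For $f\in L^2(X)$ we have
$$\int|\FF f|^2d\nu_j=\int_{\RR^d}\|\FF(f\psi_y)\|^2_{L^2(\sigma_j)}\,dy.$$
\item If $g$ is supported in a chart, within $C\rho$ of a point $s_0$ of the chart, then
$$
\Big|\,\|\FF g\|_{L^2(\sigma_j)}-\Big(\int a_j(s_0,\xi/R)|\ft g(\xi)|^2d\xi\Big)^{1/2}\Big|\le CK^{-1}\|g\|.
$$
\item If $f$ is supported in a chart, and $p$ is either $q$ or a Schwartz function, then
$$
\Big|\Big(\int_{\RR^d}\|p_j(D)(f\psi_y)\|^2dy\Big)^{1/2}-\|p_j(D)f\|\,\Big|\le CK^{-1}\|f\|.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) As a function of $y$, $\FF(f\psi_y)(\lambda)$ is the convolution of $\Psi_j$ with the measure $e_{-\lambda}f\mu$. By Plancherel's theorem its squared norm is $\int|\FF f(\lambda+\eta)|^2|\ft{\Psi_j}(\eta)|^2d\eta$. Integrate this against $\sigma_j$.

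(ii) Replace $\gamma$ by its first order Taylor polynomial at $s_0$. Then $|\FF g(\lambda)|$ becomes $|\ft g(\lambda_{s_0})|$, and the image of $\sigma_j$ under $\lambda\mapsto\lambda_{s_0}$ has density $a_j(s_0,\xi/R)$. The replacement changes $\FF g(\lambda)$ by at most
$$C|\lambda|\rho^2\|g\|_{L^1}\le CRK\rho^{2+k/2}\|g\|.$$
Since $\sigma_j$ has mass at most $CR^kK$, the error in $L^2(\sigma_j)$ is at most $CK^{(k+7)/2}R^{-1}\|g\|$, and $R=K^{k+5}$.

(iii) The operator $p_j(D)$ is convolution with $h_R(s)=R^kh(Rs)$, where $\int(1+|s|)|h(s)|ds<\infty$. For $p=q$ this holds because $h$ is a difference of two Bessel kernels. Extend $\gamma$ from the chart to a Lipschitz map on $\RR^k$, and $\psi_y$ accordingly. We have
$$
p_j(D)(f\psi_y)(s)-\psi_y(s)\,p_j(D)f(s)=\int h_R(s-t)f(t)\big(\psi_y(t)-\psi_y(s)\big)\,dt.
$$
The norm of $\psi_y(t)-\psi_y(s)$ in $L^2(dy)$ is at most $C|s-t|/\rho$. By the inequalities of Minkowski and Young, the right hand side has norm at most $C(R\rho)^{-1}\|f\|=CK^{-1}\|f\|$ in $L^2(dy\,ds)$. Finally, $\psi_y\,p_j(D)f$ has norm $\|p_j(D)f\|$ in that space.
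\end{proof}

\begin{proof}[Proof of Theorem \ref{th:screens}]
Let $\nu$ be the sum of the measures $\nu_j$ over all $j$ and over the finitely many screens in the hypothesis.

\emph{The upper bound.} We may consider one screen, and a function $f$ supported in one chart. The support of $g=f\psi_y$ has diameter at most $C\rho$. By Lemma \ref{l:local}(ii) and \eqref{upper}, for every $s_0$ in this support,
$$
\|\FF g\|^2_{L^2(\sigma_j)}\le C\|q_j(D)g\|^2+C\big(b_j(s_0)+K^{-2}\big)\|g\|^2.
$$
Average over $s_0$ with the weight $|g(s_0)|^2/\|g\|^2$, and then integrate in $y$. Parts (i) and (iii) of the Lemma give
$$
\int|\FF f|^2d\nu_j\le C\|q_j(D)f\|^2+C\int(b_j+K_j^{-2})|f|^2.
$$
The sum over $j$ is at most $C\|f\|^2$, because $\sum_jq(2^{-j}\xi)^2$ and $\sum_jb_j$ are bounded.

\emph{The lower bound.} From now on $\sigma_j$ and $\nu_j$ denote the sums over all our screens. Fix a smooth $p$ supported in $\frac12\le|\xi|\le2$ with $\sum_{j\in\ZZ}p(2^{-j}\xi)^2=1$ for $\xi\ne0$. Fix also a Lipschitz function $\chi$ with compact support in a chart. We claim that, for $j$ large and $g$ supported in $\gamma^{-1}(B(y,\rho))$,
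\begin{equation}\label{patch}
\|p_j(D)(\chi g)\|^2\le C\|\FF g\|^2_{L^2(\sigma_j)}+CK^{-1}\|g\|^2.
\end{equation}

By transversality, $|\gamma(x)-\gamma(x')|$ is at least a constant times the distance from $(x,x')$ to the set of pairs with equal images. Hence $g=g_1+\dots+g_m$, with $g_i$ supported within $C\rho$ of a point $x_i$, where either $m=1$ or $\{x_1,\dots,x_m\}$ is a crossing. Since $\gamma$ is bi-Lipschitz on the chart, at most one $\chi g_i$ is non-zero. We may assume it is $\chi g_1$, and then $x_1$ and the support of $g_1$ lie in the chart. As $\chi$ is Lipschitz,
$$
\|p_j(D)(\chi g)\|\le C\|p_j(D)g_1\|+C\rho\|g\|.
$$
Choose a screen covering $x_1$. If $m>1$, take the one provided for this point of the crossing. Let $\sigma\le\sigma_j$ be its measure. Lemma \ref{l:local}(ii), applied at the points $x_i$, gives
$$
\|\FF g_1\|_{L^2(\sigma)}\ge c\|p_j(D)g_1\|-CK^{-1}\|g\|
$$
and $\|\FF g_i\|_{L^2(\sigma)}\le CK^{-1/2}\|g\|$ for $i>1$. Since $\rho\le K^{-1}$, this proves \eqref{patch}.

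Apply \eqref{patch} to $g=f\psi_y$ and integrate in $y$. By Lemma \ref{l:local}(i) and (iii),
$$
\|p_j(D)(\chi f)\|^2\le C\int|\FF f|^2d\nu_j+CK_j^{-1}\|f\|^2.
$$
Sum over $j\ge j_0$ and over the functions $\chi$ of a finite partition of unity. We obtain
$$
\|f\|^2\le C\int|\FF f|^2d\nu+CK_{j_0}^{-1}\|f\|^2+C\sum_\chi\int_{|\xi|\le2^{j_0}}|\ft{\chi f}(\xi)|^2d\xi,
$$
with $C$ independent of $j_0$. For large $j_0$ the second term is absorbed in the left hand side. The third is $\|Tf\|^2$ for a compact operator $T$, so Lemma \ref{l:compact} applies.
\end{proof}

\section{Frames on hypersurfaces and closed manifolds}\label{s:surfaces}

Here we give two short applications of Theorem \ref{th:screens}. In the first the screen does not depend on $j$.

\begin{proof}[Proof of the existence part of Theorem \ref{th:surfaces}]
Let $n(x)$ be a unit normal at $x\in S$. Let $\Omega$ be the open set of non-zero vectors whose direction is not in the Gauss image. If $\zeta\ne0$ is tangent at $x$, the projective line through $\zeta$ and $n(x)$ is not contained in the Gauss image. Therefore the affine line $\zeta+\RR n(x)$ meets $\Omega$.

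By compactness there is a compact $E\subseteq\Omega$ whose interior meets all these lines with $x\in S$ and $\frac14\le|\zeta|\le4$. Let every $\tau_j$ be Lebesgue measure on $E$. Then $a_j(x,\zeta)$ is the length of $E\cap(\zeta+\RR n(x))$. It is bounded, and it vanishes unless $c\le|\zeta|\le C$, because $E$ is compact and contains no normal vector. By compactness again it is bounded below for $\frac14\le|\zeta|\le4$. So this is a screen which covers $S$.
\end{proof}

\begin{remark}
Take a thin band on the unit sphere of $\RR^3$ around the radial projection of the curve $(\cos t,\sin t,\cos2t)$. The curve has mean zero, so it meets every plane through the origin. Hence no projection of the band onto a plane is an immersion. If the band is thin enough, its union with the antipodal band contains no great circle, and so it has a Fourier frame.
\end{remark}

In the second application the long frequencies are essential.

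\begin{proof}[Proof of Theorem \ref{th:manifolds}]
Let $X=M$, of dimension $k$, and let $\gamma$ be the map in the statement. Up to additive constants, the functions $u\cdot\gamma$ are the polynomials of degree at most $3$. Let $\pi_x$ be the orthogonal projection of $\RR^n$ onto $T_xM$, and let
$$
\Omega=\{(\xi,\theta)\in\RR^n\times\RR:\ |\xi\cdot x-\theta|+|\pi_x\xi|>0\ \text{ for all }x\in M\}.
$$
This set is open. We claim that for $x\in M$ and $0\ne\zeta\in T_xM$ there is a $\xi$ with $\pi_x\xi=\zeta$ and $(\xi,\xi\cdot x)\in\Omega$. Indeed, $x$ is normal to $M$ at $x$, and for $\xi=\zeta+rx$ and $y\in M\setminus\{x\}$ we have
$$
\xi\cdot(y-x)=(1-x\cdot y)(h(y)-r),\qquad h(y)=\frac{\zeta\cdot(y-x)}{1-x\cdot y}.
$$
It suffices to take for $r$ a regular value of $h$, which exists by Sard's theorem.

Choose a compact $E\subseteq\Omega$ whose interior contains such a point for every $x$ and every $\frac18\le|\zeta|\le4$. Let $\tau_j$ be the image of the measure $K^{1/2}d\xi\,d\theta$ on $E$ under the map which sends $(\xi,\theta)$ to the coefficient vector $u$ of the polynomial
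$$
\xi\cdot x+\tfrac13K(\xi\cdot x-\theta)^3.
$$
The bounds on mass and support hold. With $t=\xi\cdot x-\theta$ we have $u_x=(1+Kt^2)\pi_x\xi$. Therefore
$$
a_j(x,\zeta)=K^{1/2}\int(1+Kt^2)^{-k}\,\Theta_x\Big(t,\frac{\zeta}{1+Kt^2}\Big)\,dt,
$$
where $\Theta_x$ is the density of the image of Lebesgue measure on $E$ under $(\xi,\theta)\mapsto(t,\pi_x\xi)$. Uniformly in $x$, the function $\Theta_x(t,\zeta)$ is bounded, has bounded support, and vanishes when $|t|+|\zeta|<2c_0$, for some $c_0>0$.

The range $|t|\ge c_0$ contributes at most $CK^{1/2-k}\le CK^{-1/2}$ to $a_j$. In the range $|t|<c_0$ the integrand vanishes unless $1+Kt^2$ is comparable to $|\zeta|$. So this range contributes nothing for small $|\zeta|$, and at most $C|\zeta|^{1/2-k}$ otherwise. This proves \eqref{upper}.

By the choice of $E$ we have $\Theta_x(t,\zeta)\ge c$ for $|t|\le c$ and $\frac18\le|\zeta|\le4$. The range $|t|\le cK^{-1/2}$ thus gives $a_j(x,\zeta)\ge c$ for $\frac14\le|\zeta|\le4$. The screen covers $M$, and the first assertion follows.

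By Nash's theorem \cite{Na} a closed Riemannian manifold embeds isometrically in a Euclidean space. Winding each coordinate axis around a large circle, we obtain an isometric embedding in a sphere. On the unit sphere $\gamma$ multiplies all lengths by $\sqrt6$, and dilations preserve the existence of frames. This gives the second assertion.
\end{proof}

\section{Frames on curves}\label{s:curves}

This section contains the existence part of Theorem \ref{th:curves}. Let $\gamma$ be as in Definition \ref{d:curve}, put $v(s)=\gamma'(s)$, and let $V$ be the compact set of all vectors $\pm v(s)$. We now have $k=1$ and $u_s=u\cdot v(s)$.

The first Lemma frees us from the need to compute densities. For a measure $\alpha_j$ on $\RR^d$ write
$$
I_j(v)=\int\frac{d\alpha_j(u)}{1+|u\cdot v|}.
$$

\begin{lemma}\label{l:smear}
Let $\alpha_j$ be positive measures whose masses and supports are as in Definition \ref{d:screen}. Suppose there are Borel functions $b_j\ge0$ on $V$ with $\sum_jb_j\le C$ such that, for each $v\in V$ and each $j$, one of the following holds:
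\begin{enumerate}[\rm(a)]
\item $|u\cdot v|\ge c$ on the support of $\alpha_j$, and $\alpha_j\{|u\cdot v|\le t\}\le Ct^{1/2}$ for all $t>0$;
\item $I_j(v)\le b_j(v)$.
\end{enumerate}
Suppose also that $\alpha_j\{c\le|u\cdot v(s)|\le C\}\ge c$ for all $j$ and all $s\in Y$. Then there is a screen which covers $Y$ and satisfies $a_j(s,\cdot)\le CI_j(v(s))$ for all $s\in X$.
\end{lemma}

\begin{proof}
Take $L$ large in terms of the constants in the hypothesis. Let $\tau_j$ be the image of $d\alpha_j(u)\,dt\,dz$ under $(u,t,z)\mapsto tu+z$. Here $dt$ is Lebesgue measure on $\{1/L\le|t|\le L\}$, and $dz$ is the uniform probability measure on the ball of radius $c/(2L)$ about the origin. Then
$$a_j(s,\zeta)=\int P(u\cdot v(s),\zeta)\,d\alpha_j(u),$$
where $P(\phi,\cdot)$ is the density of the image of $dt\,dz$ under $t\phi+z\cdot v(s)$.

We always have $P(\phi,\zeta)\le C/(1+|\phi|)$, so $a_j\le CI_j$. If $|\phi|\ge c$ then $P(\phi,\zeta)=0$ unless $|\phi|/(2L)\le|\zeta|\le2L|\phi|$. In case (a) it follows that $a_j(s,\zeta)$ vanishes for small $|\zeta|$ and is at most $C|\zeta|^{-1/2}$. This proves \eqref{upper}. If $c\le|\phi|\le C$ and $\frac14\le|\zeta|\le4$ then $P(\phi,\zeta)=1/|\phi|$, since $L$ is large. So the screen covers $Y$.
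\end{proof}

Planar pieces and crossings will be handled by a single vector at each scale.

\begin{lemma}\label{l:flat}
Let $n,w\in\RR^d$ be such that $w\cdot v\ne0$ for all $v\in V$ with $n\cdot v=0$. There is a screen which covers $\{s:n\cdot v(s)=0\}$ and satisfies $a_j(s,\cdot)\le C/(K_j|n\cdot v(s)|)$ at all other points.
\end{lemma}

\begin{proof}
Let $\alpha_j$ be the unit mass at $u=w+K_jn$. By compactness $|n\cdot v|+|w\cdot v|\ge3c$ on $V$. If $K_j|n\cdot v|\le c$ then $c\le|u\cdot v|\le C$, and (a) holds. In any case $K_j|n\cdot v|\le C(1+|u\cdot v|)$, so $I_j(v)\le C/(K_j|n\cdot v|)$. The sum of these bounds over the $j$ with $K_j|n\cdot v|>c$ is a geometric series, bounded uniformly in $v$. Apply Lemma \ref{l:smear}.
\end{proof}

We come to the main step. When the Gauss image is itself curved, we use the lines which just miss it on its outer side. Notice that the upper bound below holds for every $v\in V$, wherever it lies. For this reason the different parts of the curve need not be in general position.

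\begin{lemma}\label{l:convex}
Let $x_0,x_1,x_2$ be linear functionals on $\RR^d$ with no common zero on $V$. Let $F\in C^1[0,1]\cap C^2(0,1]$, and suppose $F''(\theta)$ is comparable to $\theta^a$ for some $a>-1$. Then some screen covers the set $Y$ of all $s$ such that, at $v(s)$,
$$
x_0\ne0,\qquad0\le x_1/x_0\le1,\qquad x_2/x_0=F(x_1/x_0).
$$
\end{lemma}

\begin{proof}
Consider the measures $dm=F''d\theta$ and $d\omega=(F'')^{1/2}d\theta$ on $[0,1]$. If $I$ is an interval with right endpoint $e$, then $m(I)$ and $\omega(I)$ are comparable to $|I|e^a$ and $|I|e^{a/2}$. Consequently there is an $N\ge2$ such that, for all intervals $I\subseteq J\subseteq[0,1]$,
\begin{equation}\label{weights}
c|I|m(I)\le\omega(I)^2\le|I|m(I),\qquad m(I)\ge c\,(|I|/|J|)^N\,m(J).
\end{equation}
Put $\delta=1/(2N)$. For $v\in\RR^d$, with $x_i=x_i(v)$, define
$$
G(\theta)=x_2-F(\theta)x_0-F'(\theta)(x_1-\theta x_0),\qquad u_\theta\cdot v=x_0+KG(\theta).
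$$
The last expression is linear in $v$, so it defines a vector $u_\theta$, and $|u_\theta|\le CK$. Let $\alpha_j$ be the image of $K^{1/2}\omega$ under $\theta\mapsto u_\theta$. We check the hypotheses of Lemma \ref{l:smear}, using
$$
G'(\theta)=F''(\theta)(\theta x_0-x_1).
$$
Fix $v\in V$. Replacing $v$ by $-v$ we may assume $x_0\ge0$. Let $c_0>0$ be a small constant.

\emph{Case 1: $x_0\ge c_0$.} Put $x=x_1/x_0$. The function $G$ attains its minimum $r=r(v)$ at the point $\theta_*$ of $[0,1]$ nearest to $x$, and is strictly monotone on each side of it. We claim that for $t>0$ and $\Delta\ge0$
\begin{equation}\label{sublevel}
\omega\{\Delta\le G-r\le\Delta+t\}\le Ct^{1/2}\min(1,t/\Delta)^\delta.
\end{equation}
The set in question consists of at most two intervals, one on each side of $\theta_*$. Let $I$ be one of them and let $\theta_1$ be its endpoint farther from $\theta_*$. Let $J$ be the interval between $\theta_*$ and $\theta_1$, and put $h=|\theta_1-x|\ge|J|$. We have $|\theta-x|\le h$ on $J$, and $|\theta-x|\ge h/2$ on the half of $I$ next to $\theta_1$. Hence, by \eqref{weights},
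$$
t\ge\int_I|G'|\ge c\,h\,m(I),\qquad\Delta\le\int_J|G'|\le C\,h\,m(J).
$$
It follows that $\omega(I)^2\le|I|m(I)\le Ct|I|/|J|$ and that $(|I|/|J|)^N\le C\min(1,t/\Delta)$. This proves \eqref{sublevel}.If $Kr\ge-c_0/2$ then $u_\theta\cdot v\ge c_0/2+K(G-r)$, and \eqref{sublevel} with $\Delta=0$ gives (a).

Suppose that $Kr<-c_0/2$, and let $t\ge1$. Where $|u_\theta\cdot v|\le t$ we have $|G|\le Ct/K$. If $Ct/K\le|r|/2$ we use \eqref{sublevel} with some $\Delta\ge|r|/2$, and otherwise we use it with $\Delta=0$. Either way
\begin{equation}\label{level}
\alpha_j\{|u\cdot v|\le t\}\le Ct^{1/2+\delta}(K|r|)^{-\delta}.
\end{equation}
Since $\delta<\frac12$, summing over dyadic $t$ gives $I_j(v)\le C(K_j|r|)^{-\delta}$. The number $r$ does not depend on $j$. So the sum of these bounds over the $j$ with $K_j|r|>c_0/2$ is bounded uniformly in $v$.

\emph{Case 2: $x_0<c_0$ and $|x_1|\ge2c_0$.} Now $G$ is monotone and $|G'|\ge c_0F''$. The set $I=\{|G|\le Ct/K\}$ is an interval with $m(I)\le Ct/K$. By \eqref{weights} we have $|I|^N\le Cm(I)$, and so $\omega(I)\le C(t/K)^{1/2+\delta}$. Thus \eqref{level} holds with $1$ in place of $|r|$, and $I_j(v)\le CK_j^{-\delta}$.

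\emph{Case 3: $x_0<c_0$ and $|x_1|<2c_0$.} The three functionals have no common zero on $V$. If $c_0$ is small enough it follows that $|x_2|\ge c$ and $|G|\ge c$. Hence $I_j(v)\le CK_j^{-1/2}$.

It remains to cover $Y$. There $|x_1|,|x_2|\le C|x_0|$, so $|x_0|$ is bounded below and we may assume that Case 1 applies. We have $x\in[0,1]$ and $r=G(x)=0$. Choose an interval $I\subseteq[0,1]$ containing $x$ with $K|I|m(I)=\min(1,Km([0,1]))$. On $I$ we have $0\le G\le C|I|m(I)$, so $c_0\le u_\theta\cdot v\le C$. By \eqref{weights} we have $K^{1/2}\omega(I)\ge c$, which is what Lemma \ref{l:smear} requires.
\end{proof}

\begin{proof}[Proof of the existence part of Theorem \ref{th:curves}]
We verify the hypotheses of Theorem \ref{th:screens}. The \emph{span} of a piece is the linear span of its tangent vectors. By analyticity, a vector which is not orthogonal to the span of a piece is orthogonal to only finitely many of its tangent directions.

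Suppose the span of a piece lies in a two-dimensional subspace $W$. Choose $n\perp W$ so that $n$ is not orthogonal to any span which is not contained in $W$. (If $d=2$ take $n=0$.) Then $V\cap n^\perp$ is the union of $V\cap W$ and a finite set. By our hypothesis $V$ misses some direction of $W$. So there is a $w$ with $w\cdot v\ne0$ on the compact set $V\cap W$, and after a small perturbation of $w$ this holds on $V\cap n^\perp$. Lemma \ref{l:flat} gives a screen covering the piece.

Suppose next that the span of a piece has dimension at least $3$. A generic linear map $\RR^d\to\RR^3$ is surjective on this span. It also has no zero on $V$, because $V$ is a finite union of arcs. Along the piece, the three components of the image of $v(s)$ are linearly independent analytic functions. Given a point $s_0$ of the piece, we can choose coordinates $x_0,x_1,x_2$ in $\RR^3$ for which these components vanish at $s_0$ to orders $0<n_1<n_2$. On a short one-sided neighborhood of $s_0$ we then have, after changing signs, $x_1/x_0\ge0$ and $x_2/x_0=F(x_1/x_0)$, where
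$$
F(\theta)=\theta^{n_2/n_1}h(\theta^{1/n_1}),\qquad h\text{ analytic},\quad h(0)>0.
$$
Near $0$ the function $F''(\theta)$ is comparable to $\theta^a$, with $a=n_2/n_1-2>-1$. After we rescale $x_1$, Lemma \ref{l:convex} gives a screen covering this neighborhood. Finitely many such neighborhoods cover the piece.

Finally, let $\{s_1,\dots,s_m\}$ be a crossing. A generic $n\perp v(s_1)$ satisfies $n\cdot v(s_i)\ne0$ for $i>1$, and is orthogonal to no span other than $\RR v(s_1)$. Then $V\cap n^\perp$ is finite, and Lemma \ref{l:flat} with a generic $w$ gives the screen required at $s_1$.
\end{proof}

\section{The case of a line in the Gauss image}\label{s:lines}

We now prove the non-existence statements. Let $W\subseteq\RR^d$ be a two-dimensional subspace and let $\ell$ be the corresponding projective line. Write $\lambda=\lambda'+\lambda''$ with $\lambda'\in W$ and $\lambda''\perp W$, and put $k=d-1$. For a positive measure $\nu$ and $H\ge1$ define
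$$
D_\nu(H)=H^{-(d-2)}\int_{|\lambda''|\le H,\ |\lambda|\le H^2}\frac{d\nu(\lambda)}{H+|\lambda|}.
$$
We will see that the upper frame bound keeps $D_\nu$ bounded, while the lower bound makes it unbounded.

\begin{lemma}\label{l:bounded}
Let $\nu$ be a frame measure for each of finitely many hypersurfaces. Then $\nu\{|\lambda|\le H\}\le CH^k$ for $H\ge1$. If the Gauss images of these hypersurfaces together cover $\ell$, then $D_\nu$ is bounded.
\end{lemma}

\begin{proof}
Let $n$ be a unit normal to one of the hypersurfaces, $S$, at a point $x$. Let $\pi_n$ be the projection onto $n^\perp$. If $|\pi_n\lambda|\le2H$ and $|\lambda|\le H^2$, then $\lambda\cdot y$ varies by less than $\frac1{10}$ for $y\in S\cap B(x,c/H)$. This set has area at least $cH^{-k}$. The upper frame bound, applied to its indicator function, gives
$$
\nu\{|\pi_n\lambda|\le2H,\ |\lambda|\le H^2\}\le CH^k.
$$
The first assertion follows. For the second, integrate over all unit vectors $n\in W$. If $|\lambda''|\le H$, the set of those $n$ with $|\pi_n\lambda|\le2H$ has length at least $cH/(H+|\lambda|)$. We obtain $H^{d-1}D_\nu(H)\le CH^k$.
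\end{proof}

For a hypersurface $S$ let $\Reg\subseteq\PP^{d-1}$ be the set of normal directions at interior points of non-zero Gaussian curvature. This set is open. We say that $\Reg$ \emph{borders on $\ell$} if there are an arc of $\ell$ and a $c>0$ such that, for all small $\eps$, every ball of radius $\eps$ centered on the arc contains a ball of radius $c\eps$ lying in $\Reg$. The line itself need not meet $\Reg$.

\begin{lemma}\label{l:unbounded}
If $\nu$ is a frame measure for $S$ and $\Reg$ borders on $\ell$, then $D_\nu$ is unbounded.
\end{lemma}

\begin{proof}
Write $[\zeta]$ for the direction of $\zeta$, $N$ for the Gauss map and $\kappa$ for the Gaussian curvature. Let $\beta\in C_c^\infty(\Reg)$ be real. Write $\beta^2=\sum\beta_i^2$, a finite sum, where each $\beta_i$ is smooth and supported in the image of a small interior patch on which $N$ is a diffeomorphism. On that patch put $f_i=|\kappa|^{1/2}\beta_i\circ N$. Then $\sum\|f_i\|^2=\int\beta^2$, and by stationary phase \cite[\S7.7]{Ho}
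$$
\sum_i|\ft{f_i\mu}(\zeta)|^2=U(\zeta)+O_\beta\big((1+|\zeta|)^{-d}\big),\qquad U(\zeta)=\frac{\beta([\zeta])^2}{(1+|\zeta|)^{k}}.
$$
By Lemma \ref{l:bounded} the error term is $\nu$-integrable. So the upper frame bound shows that $U$ is $\nu$-integrable. Since $\beta$ is arbitrary,
\begin{equation}\label{converges}
\int_{[\lambda]\in E}(1+|\lambda|)^{-k}d\nu(\lambda)<\infty\qquad\text{for every compact }E\subseteq\Reg.
\end{equation}

Let $\eps=2^{-L}$ with $L$ large. Constants without subscripts will not depend on $L$. As $\Reg$ borders on $\ell$, we can choose $0\le\beta\le1$, supported within distance $\eps$ of $\ell$, so that $\int\beta^2\ge c\eps^{d-2}$ and the closed $c\eps$-neighborhood $E$ of the support lies in $\Reg$. Let $R=2^r$. Apply the lower frame bound to the functions $f_ie_\eta$, sum over $i$, and average over $\eta$ in
$$
Q=\{|\eta'|\le R,\ |\eta''|\le\eps R\}.
$$
The average of $(1+|\lambda-\eta|)^{-d}$ is $O_\eps(R^{-d}\log R)$ for $|\lambda|\le4R$, and $O(|\lambda|^{-d})$ otherwise. So the error term contributes $O_\eps(R^{-1}\log R)$. Thus, for large $r$,
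\begin{equation}\label{average}
c\eps^{d-2}\le\int\overline U\,d\nu,\qquad\overline U(\lambda)=\frac1{|Q|}\int_QU(\lambda-\eta)\,d\eta.
\end{equation}

The function $U$ is supported in $\{|\zeta''|\le\eps|\zeta|\}$. Hence $\overline U$ is supported in $\{|\lambda''|\le\eps(3R+|\lambda|)\}$, and
$$\overline U(\lambda)\le C(R+|\lambda|)^{-k}.$$
This bound is clear for $|\lambda|>4R$. For $|\lambda|\le4R$ it holds because $|Q|\ge c\eps^{d-2}R^d$, while the integral of $U$ over $\{|\zeta|\le6R\}$ is at most $C\eps^{d-2}R$.

If $|\lambda|>R/\eps^2$ and $\overline U(\lambda)\ne0$, then $[\lambda]$ is within $C\eps^2$ of the support of $\beta$, and so lies in $E$. By \eqref{converges} the contribution of these $\lambda$ to \eqref{average} tends to $0$ as $r\to\infty$. We split the remaining $\lambda$ dyadically. With
$$
M(i,m)=2^{-(d-2)i-m}\,\nu\{|\lambda|\le2^m,\ |\lambda''|\le2^{i+2}\}
$$
the result is
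\begin{equation}\label{blocks}
\sum_{m=r}^{r+2L}M(m-L,m)\ge c\qquad\text{for }L\ge L_0\text{ and }r\ge r_0(L).
\end{equation}

Suppose that $D_\nu$ is bounded. Then
$$\sum_{L=0}^iM(i,i+L)\le CD_\nu(2^{i+2})\le C$$
for every $i$. Fix $L_1>L_0$, keep only the terms with $L_0\le L\le L_1$, and average over $I\le i\le2I$. Letting $I\to\infty$ and using \eqref{blocks} we get
$$
\sum_{L=L_0}^{L_1}\frac c{2L+1}\le C.
$$
This is false when $L_1$ is large.
\end{proof}

\begin{remark}\label{r:closed}
A closed hypersurface has a normal in every direction, and its curvature is non-zero at a point farthest from the origin. Take any line $\ell$ that meets $\Reg$. The two Lemmas show that there is no Fourier frame.
\end{remark}

Cylinders have no curved points, and they need a separate argument.

\begin{lemma}\label{l:cylinder}
An analytic surface $S\subseteq\RR^3$ with analytic boundary, whose Gauss image is equal to $\ell$, has no frame measure.
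\end{lemma}

\begin{proof}
Near each of its points $S$ is part of a cylinder $\{(\gamma(s),z)\}\subseteq W\times\RR$, where $\gamma$ has unit speed. By a \emph{disk} we mean a closed Euclidean disk in the coordinates $(s,z)$ which is contained in $S$.

We first show that the normals of finitely many disks cover $\ell$. By compactness it is enough to cover a neighborhood of a given $n\in\ell$ on a given side. Take points $(s_i,z_i)$ of $S$ whose normals tend to $n$ strictly from that side. We may assume that they converge to $(0,0)$ and that $s_i>0$. It suffices to find a disk whose $s$-range contains an interval $[0,s_0]$ with $s_0>0$. This is clear if the line $s=0$ contains interior points of $S$ near $(0,0)$. If it does not, then the boundary is tangent to it at $(0,0)$, and $S$ is locally $\{s\le h(z)\}$ or $\{s\ge h(z)\}$. The first possibility would make $(0,z_i)$ an interior point. In the second we take a disk tangent to the boundary at $(0,0)$.

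Suppose $\nu$ is a frame measure. The surface contains a rectangle $J_0\times I_0$ over an arc $\gamma(J_0)$ of non-zero curvature. Take $0\ne\chi\in C_c^\infty(I_0)$, and let $\nu'$ be the image of $|\ft\chi(\lambda'')|^2d\nu$ under $\lambda\mapsto\lambda'$. Testing with functions $g(s)\chi(z)$ shows that $\nu'$ is a frame measure for the plane arc $\gamma(J_0)$. By Lemma \ref{l:unbounded} with $d=2$, the function $D_{\nu'}$ is unbounded.

Now take one of our finitely many disks, and a point $s$ of its $s$-range $J$ at distance $\Delta(s)$ from the endpoints. The part of the disk over $[s-c/H,s+c/H]$ has area at least $cH^{-1}\Delta(s)^{1/2}$. Test the upper frame bound with its indicator function multiplied by $e^{2\pi itz}$. As in Lemma \ref{l:bounded}, for every real $t$,
$$
\nu\{|\lambda''-t|\le c,\ |\lambda'\cdot\gamma'(s)|\le H,\ |\lambda'|\le H^2\}\le CH\Delta(s)^{-1/2}.
$$
Since $\ft\chi$ decays rapidly, the same bound holds for $\nu'\{|\lambda'\cdot\gamma'(s)|\le H,\ |\lambda'|\le H^2\}$. Integrate over $s\in J$ and sum over the disks. Each $\lambda'$ is normal to one of the disks somewhere, so it is counted on a set of $s$ of length at least $cH/(H+|\lambda'|)$. As $\Delta^{-1/2}$ is integrable, $D_{\nu'}$ is bounded. This is a contradiction.
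\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:curves}]
Suppose that the Gauss image contains $\ell$ and that $\nu$ is a frame measure. A piece whose span is not contained in $W$ has only finitely many tangent directions in $\ell$. So the tangents of the pieces parallel to $W$ cover all but finitely many points of $\ell$, and by compactness they cover $\ell$. Cut these pieces into simple arcs and translate the arcs into $W$. The image of $\nu$ under $\lambda\mapsto\lambda'$ is a frame measure for each of them. Their normals take every direction in $W$, and one of them has a point of non-zero curvature. Lemmas \ref{l:bounded} and \ref{l:unbounded}, with $d=2$, now contradict each other.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:surfaces}]
Suppose that the Gauss image contains $\ell$ and that $\nu$ is a frame measure. By Lemmas \ref{l:bounded} and \ref{l:unbounded}, the set $\Reg$ does not border on $\ell$.

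In case (1) the Gauss map is a local diffeomorphism up to the boundary. Within distance $\eps$ of any point of $S$ there is an interior ball of radius $c\eps$. So $\Reg$ borders on $\ell$, a contradiction.

In case (2) we use standard facts on subanalytic sets \cite{BM}. The Gauss image of a component of $S$ meets $\ell$ in finitely many points and arcs. So the components for which an arc occurs suffice to cover $\ell$. Let $S'$ be one of them. If its curvature is not identically zero, then its set $\Reg'$ of normals at curved interior points is open, subanalytic and dense in its Gauss image, and we let $Z$ be the boundary of $\Reg'$. Otherwise we let $Z$ be its Gauss image, which has measure zero by Sard's theorem.

In both cases $Z$ is subanalytic of dimension at most $1$, so the closure of $Z\setminus\ell$ meets $\ell$ in a finite set. Hence there is a small open disk $O\subseteq\PP^2$, centered at a point of $\ell$ in the Gauss image of $S'$, with $O\cap Z\subseteq\ell$.

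In the first case each half of $O\setminus\ell$ is either contained in $\Reg'$ or disjoint from it. One half is contained in it, because the center is in the closure of $\Reg'$. Then $\Reg$ borders on $\ell$, which we have excluded. In the second case the Gauss map sends a non-empty open subset of $S'$ into $\ell$, and by analyticity it sends all of $S'$ into $\ell$. The union of these components is therefore a surface with Gauss image $\ell$. Since $\nu$ is a frame measure for it, this contradicts Lemma \ref{l:cylinder}.
\end{proof}

\end{document}
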